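\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1}.}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
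\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Termination of fourfold flips in char $p>5$]{Termination of flips for fourfold generalized pairs in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14G17, 14B05}
\keywords{Termination of flips. Generalized pairs. Fourfolds. Positive characteristic}

\begin{abstract}
Let $k$ be algebraically closed of characteristic $p>5$. We prove that every sequence of flips of an NQC lc generalized pair of dimension at most four over $k$ is finite, provided, in dimension four, that log resolutions exist. Pseudo-effectivity is not assumed. The main ingredients are the existence of fourfold pl-flips and a bound for the branches of the exceptional divisors on a terminal model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are quasi-projective over a fixed algebraically closed field $k$ of characteristic $p>5$.

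In characteristic zero, flips terminate for klt threefolds \cite{Kaw92} and for NQC lc generalized pairs of dimension three \cite{CT23}. In dimension four, termination was proved for terminal varieties \cite{KMM87}, for canonical pairs \cite{Fuj05}, and under various positivity assumptions \cite{AHK07,CT23}. The recent manuscripts \cite{OAI26a,OAI26b} treat projective lc fourfolds, and compact K\"ahler generalized lc fourfolds, with rational coefficients and no positivity assumption.

Less is available in positive characteristic. Waldron \cite{Wal18} proved termination for effective lc threefold pairs. Yang, Ye and Zhang \cite[Theorem 1.1]{YYZ24} proved it for NQC lc generalized pairs of dimension at most three with $K_X+B+\Mm_X$ pseudo-effective. The literature on fourfolds assumes the existence of log resolutions. Under this assumption certain birational and semistable programs can be run and terminate \cite{HW23,XX21}, and the cone theorem holds for effective pairs \cite{Wal26}.

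Our aim is to remove pseudo-effectivity from the theorem of Yang, Ye and Zhang and, under the same assumption on resolutions, to extend it to dimension four.

\begin{thm}[Termination of flips]\label{main}
Let $(X,B,\Mm)/U$ be an NQC lc generalized pair of dimension $\leq4$ over $k$. If $\dim X=4$, assume that varieties birational to $X$ have log resolutions (Hypothesis \ref{res}). Then every sequence of $(K_X+B+\Mm_X)$-flips over $U$ is finite.
\end{thm}

The coefficients may be real, $X$ need not be $\Qq$-factorial, and the flips need not be extremal.

\begin{rem}
The theorem is unconditional in dimension three. We have not been able to remove Hypothesis \ref{res} in dimension four, nor the condition $p>5$, which enters through Theorem \ref{known}. The theorem concerns flips that are given. We do not prove a general contraction theorem for fourfolds.
\end{rem}

The proof takes place on dlt and terminal models. To construct them we need the following result, which does not use Hypothesis \ref{res}.

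\begin{thm}[Existence of pl-flips]\label{pl}
Let $(X,S+B)$ be a $\Qq$-factorial plt pair of dimension $\leq4$ with $S=\lfloor S+B\rfloor$ prime. Let $f\colon X\to Z$ be a small projective birational contraction of relative Picard number one such that $-(K_X+S+B)$ and $-S$ are $f$-ample. Then the flip of $f$ exists.
\end{thm}

We use Shokurov's restricted algebra \cite{Sho03} and, as in \cite{HX15}, replace vanishing theorems by the trace of Frobenius. The inductive lifting of sections in Proposition \ref{fga} adapts the technique of \cite{Siu98,Pau07,HM10}.

The second ingredient is the following inequality. The rank $\rho$ is defined in Section \ref{conv}.

\begin{thm}[Branch inequality]\label{branch}
Let $f\colon T\to X$ be a projective birational morphism of normal varieties of dimension $n\in\{3,4\}$ satisfying Hypothesis \ref{res}. Assume that $T$ is $\Qq$-factorial and terminal, and that $X$ has rational singularities in codimension two. Let $D$ be a reduced $f$-exceptional divisor with normalization $D^\nu$. For a point $\eta\in D$ of codimension two in $T$, let $r(\eta)$ be the number of points of $D^\nu$ over $\eta$. Then
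$$\sum_\eta(r(\eta)-1)\leq\rho(D^\nu)+\sigma,$$
where $\sigma$ is the number of divisors over $T$ of log discrepancy $2$ whose center lies in $D$ and has codimension three in $T$.
\end{thm}

In characteristic zero, an inequality of this kind is due to \cite{OAI26a,OAI26b}. So is the plan of Section \ref{kltsec}, which combines it with an integer-valued form of the difficulty of \cite{AHK07}. Their argument uses Hodge theory and the minimal model program in characteristic zero. Here we use the threefold program over strictly henselian rings and an explicit negative definite quadratic form. We also choose the weights so as to allow real coefficients.

\section{Preliminaries}

\subsection{Conventions}\label{conv}
Our terminology is that of \cite{KM98,Kol13,BZ16}, and $a(E,\cdot)$ is the log discrepancy. We write $V^\nu$ for the normalization of $V$. For an $\Rr$-divisor $D$ on a normal variety $V$ we put $H^0(V,D)=H^0(V,\Oo_V(\lfloor D\rfloor))\subset k(V)$. Cohomology and Borel--Moore homology written without coefficients are \'etale with coefficients in $\Ql$, where $\ell\neq p$. Tate twists are omitted.

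\begin{hyp}\label{res}
For every variety $V$ birational to $X$ and every closed subset $Z\subsetneq V$, there is a projective log resolution of $(V,Z)$ which is an isomorphism over the snc locus of $(V,Z)$.
\end{hyp}

This holds if $\dim X\leq3$ \cite{CP,CJS20}. It is assumed for all fourfolds below, except in Lemma \ref{keel} and Section \ref{plsec}.

For a normal variety $V$ of dimension $d$, let $\rho(V)$ be the dimension of the span of the divisor classes in $H^{\BM}_{2d-2}(V)$. For a disjoint union we add these numbers. A birational map is \emph{proper} if its graph is proper over both sides.

\begin{lem}\label{rho}
If a proper birational map $V\bir V'$ of normal varieties contracts $a$ prime divisors and its inverse contracts $b$, then $\rho(V)-\rho(V')=a-b$.
\end{lem}
\begin{proof}
Using a common resolution, we may assume that $V$ is smooth and $V\to V'$ is a projective morphism. Push-forward maps one span onto the other. By the localization sequence its kernel is spanned by the exceptional divisors, and these are independent by the negativity lemma.
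\end{proof}

\subsection{Generalized pairs and quasi-flips}

\begin{defn}
A \emph{generalized pair} $(X,B,\Mm)$ consists of a normal variety $X$, an $\Rr$-divisor $B\geq0$ and a b-divisor $\Mm=\sum\mu_j\Mm_j$, with $K_X+B+\Mm_X$ $\Rr$-Cartier. Here $\mu_j>0$, each $\Mm_j$ is b-Cartier and nef over $X$, and this expression is kept fixed. It is an \emph{NQC generalized pair over $U$} if $X$ is projective over $U$ and each $\Mm_j$ is nef over $U$.

It is \emph{terminal} if it is klt and all exceptional divisors have log discrepancy $>1$. It is \emph{dlt} if it is lc and there is an open set $X^\circ$, meeting every lc center, such that $(X^\circ,B)$ is log smooth and the $\Mm_j$ descend to a projective birational model which is isomorphic to $X$ over $X^\circ$.
\end{defn}

A \emph{flip} is a diagram $X\to Z\leftarrow X^+$ of small projective birational morphisms of normal varieties, not isomorphisms, such that $-(K_X+B+\Mm_X)$ and $K_{X^+}+B^++\Mm_{X^+}$ are ample over $Z$. Here $B^+$ is the strict transform of $B$. The following variant of a notion of Shokurov \cite{Sho04} is stable under adjunction.

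\begin{defn}
A \emph{quasi-flip} with \emph{loci} $N,N'$ is a proper birational map $(X,B,\Mm)\bir(X',B',\Mm)$ of lc generalized pairs, with closed subsets $N\subsetneq X$ and $N'\subsetneq X'$, such that:
\begin{enumerate}
\item the map restricts to an isomorphism $X\setminus N\cong X'\setminus N'$;
\item on a common model $X\xleftarrow{g}W\xrightarrow{g'}X'$, the divisor
$$F=g^*(K_X+B+\Mm_X)-g'^*(K_{X'}+B'+\Mm_{X'})$$
is effective with support $g^{-1}(N)=g'^{-1}(N')$.
\end{enumerate}
It is \emph{trivial} if $N=\emptyset$. A sequence of quasi-flips $(X_i,B_i,\Mm)\bir(X_{i+1},B_{i+1},\Mm)$, with loci $N_i\subset X_i$ and $N_i'\subset X_{i+1}$, is a \emph{DCC sequence} if the coefficients of all the $B_i$ lie in one set satisfying the descending chain condition.
\end{defn}

Thus no log discrepancy decreases under a quasi-flip. That of $E$ increases exactly when the center of $E$ lies in $N$, or equivalently in $N'$. In particular, $N'$ contains no lc center.

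\begin{lem}\label{qflip}
\begin{enumerate}
\item A flip is a quasi-flip whose loci are the two exceptional loci. These have the same image in $Z$.
\item A non-trivial quasi-flip satisfies $\dim N+\dim N'\geq\dim X-1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W$ be the normalized graph. In (1), $F$ is exceptional and anti-ample over $Z$. So it is effective, and its support is the union of the positive-dimensional fibers of $W\to Z$. Where one of the two small morphisms is an isomorphism, the other is crepant, hence also an isomorphism. In (2), $\Supp F$ is a non-zero divisor which is finite over $N\times N'$.
\end{proof}

\subsection{Results used in the proofs}

\begin{thm}\label{known}
\begin{enumerate}
\item \cite{Bir16,BW17,HNT20,DW22}, \cite[Section 9]{BMP23}. Let $(V,\Delta)$ be a klt pair of dimension $\leq3$, projective over a variety or over a (strictly) henselized local ring of a variety. The cone and base point free theorems hold for $(V,\Delta)$ and $\Rr$-divisors. The pair has a small $\Qq$-factorialization and a $\Qq$-factorial terminalization. If $V$ is birational to the base, the pair has a log canonical model over it. For a $\Qq$-factorial dlt pair of dimension $\leq 3$ birational to such a base, an MMP can be run and terminates.
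\item \cite[Theorem 3 and Section 3]{BK23}. Let $(V,\Delta)$ be a klt pair of dimension $\leq3$ over $k$ and $D$ a Weil divisor. If $D+\Delta'$ is $\Rr$-Cartier for some $0\leq\Delta'\leq\Delta$, then $\Oo_V(D)$ is Cohen--Macaulay.
\item \cite{ST20}. An $F$-finite two-dimensional klt singularity of characteristic $p>5$ is strongly $F$-regular.
\end{enumerate}
\end{thm}

\begin{lem}\label{keel}
Let $(X,S+B)$ be a $\Qq$-factorial plt pair of dimension $\leq4$, projective over $Z$, with $S=\lfloor S+B\rfloor$ prime. Then $S^\nu\to S$ is a universal homeomorphism. If $L$ is a $\Qq$-divisor such that $L$ is nef and $L-S$ and $L-(K_X+S+B)$ are ample over $Z$, then $L$ is semi-ample over $Z$.
\end{lem}
\begin{proof}
We argue as in \cite{HW23}. The divisor $S$ is regular in codimension one \cite[2.31]{Kol13}. Being $\Qq$-Cartier, it is connected in codimension one in every strict localization of $X$ \cite[XIII, 2.1]{SGA2}. Hence it is geometrically unibranch, which is the first claim. By adjunction and Theorem \ref{known}(1), $L|_{S^\nu}$ is semi-ample over $Z$, and so is $L|_S$. Since $L-S$ is ample, Keel's theorem \cite{Kee99}, in the relative form of \cite{CT20}, shows that $L$ is semi-ample over $Z$.
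\end{proof}

\section{Existence of pl-flips}\label{plsec}

\subsection{Algebras stable under the trace map}
Let $K$ be a function field over $k$, let $q>1$ be a power of $p$, and let $\theta\neq0$ be a rational section of $\omega^{1-q}$. By duality for Frobenius, $\theta$ defines an additive map $\psi=\psi_\theta\colon K\to K$ with $\psi(a^qb)=a\psi(b)$. On a normal model $V$ put $\Delta_V=\frac1{q-1}\dv_V\theta$. Then $K_V+\Delta_V\sim_\Qq0$, and these sub-pairs are crepant to each other. If a prime divisor has coefficient $\delta$ and its local ring has maximal ideal $\mathfrak m$, then
\begin{equation}\label{dvr}
\psi^e(\mathfrak m^j)=\mathfrak m^{\lfloor(j+(q^e-1)\delta)/q^e\rfloor}\qquad(j\in\Zz).
\end{equation}

\begin{lem}\label{trace}
Let $V$ be smooth and projective over an affine variety. Suppose that $\Delta_V$ has snc support and coefficients $<1$, and put $E=-\lfloor\Delta_V\rfloor$. Let $H$ and $G$ be divisors with $H$ ample. If $l$ is large, then for every $c\in K^*$ and all $e\gg0$,
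$$H^0(lH+G+E)\subset\psi^e\big(c\,H^0(q^e(lH+G))\big).$$
\end{lem}
\begin{proof}
The pair $(V,\{\Delta_V\})$ is strongly $F$-regular. So $\psi(\Oo(E))=\Oo(E)$, and $\psi^{e_0}(c\Oo)\supset\Oo(E)$ for some $e_0$. Put $G_i=q^i(lH+G)+E$. Fujita vanishing for the kernel of $\psi$ on $\Oo(E)$ gives $\psi(H^0(G_{i+1}))=H^0(G_i)$ for all $i\geq0$, once $l$ is large. Serre vanishing gives $H^0(G_i)\subset\psi^{e_0}(cH^0(q^{e_0+i}(lH+G)))$ for $i\gg0$. Now apply $\psi^i$.
\end{proof}

\begin{prop}\label{fga}
Let $A_m\subset K$ $(m\in\Zz)$ be non-zero subspaces with $A_mA_{m'}\subset A_{m+m'}$ and $\psi(A_{qm})\subset A_m$. Assume that $W=\Spec A_0$ is a variety of dimension $\leq3$ with function field $K$, and that $(W^\nu,\Delta_{W^\nu})$ is a klt pair with effective boundary. Then there are a normal variety $S^+$, projective and birational over $W$, an ample $\Qq$-divisor $L^+$ on $S^+$, and $0\neq c\in A_0$, such that
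$$c\,H^0(S^+,mL^+)\subset A_m\subset H^0(S^+,mL^+)\qquad(m\geq0).$$
Moreover, $\{mL^+\}\leq\Delta_{S^+}$ for all $m\in\Zz$.
\end{prop}
\begin{proof}
After dividing $A_m$ by the $m$-th power of an element of $A_1$, we may assume that $1\in A_1$. Fix $0\neq y\in A_{-1}$. Since $y^mA_m\subset A_0$ for $m\geq0$, these $A_m$ are finite $A_0$-modules. Let $V_0$ be a $\Qq$-factorial terminalization of $(W^\nu,\Delta_{W^\nu})$. Let $P_m$ be the least divisor on $V_0$ with $A_m\subset H^0(V_0,P_m)$. The sequence $P_m$ is superadditive and $0\leq P_m\leq m\dv y$, so $L=\lim P_m/m=\sup P_m/m$ is an $\Rr$-divisor. Choose an effective anti-ample Cartier divisor $F_0$ on $V_0$ whose support contains that of $L$.

Call $g\in K$ \emph{almost integral in degree $m$} if some $0\neq c\in A_0$ satisfies $cg^r\in A_{rm}$ for all $r\geq0$. If $g^d$ is almost integral in degree $dm$, then $g$ is so in degree $m$. If a finite $A_0$-module $I$ is generated by such elements, then a single $c$ satisfies $cI^r\subset A_{rm}$ for all $r$.

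\step1 For every $\epsilon>0$ we find a log resolution $V$ of $(V_0,\Delta_{V_0})$, a very ample divisor $H$ on $V$ with push-forward $H_0$ on $V_0$, an integer $d>0$ and $\epsilon'>0$, such that
$$H^0(V,lH)\subset A_{ld}\quad(l\geq1),\qquad L-\epsilon F_0\leq H_0/d\leq L-\epsilon'F_0.$$
Take $m$ large, and take $V$ on which $A_m$ generates a line bundle $\Oo(P)$. The ring $\bigoplus_lH^0(lP)$ is finite over $\bigoplus_lA_m^l$, so some $0\neq c\in A_0$ satisfies $cH^0(lP)\subset A_{lm}$ for all $l$. As $V_0$ is $\Qq$-factorial, there is an effective anti-ample divisor $F$ on $V$ whose push-forward is a positive multiple of $F_0$. For $r\gg0$, the ample divisor $H=rP-F$ and $d=rm$ satisfy the two inequalities, and $cH^0(lH)\subset A_{ld}$. By Lemma \ref{trace}, $H^0(lH)\subset A_{ld}$ for $l\gg0$. Replace $(H,d)$ by a multiple.

\step2 We show that for $a\geq1$ and $\epsilon>0$, every $g\in H^0(V_0,aL-\epsilon F_0)$ is almost integral in degree $a$.

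Apply Step 1 with $\epsilon/a$. Since $(V_0,\Delta_{V_0})$ is terminal, $E=-\lfloor\Delta_V\rfloor$ contains all exceptional divisors of $V\to V_0$. Hence $s=g^d\in H^0(V,aH+bE)$ for some $b\geq1$. Put $G_j=lH+jE$ for $0\leq j\leq b$. For $l$ large, Lemma \ref{trace} applies to each $G_j$, and
$$H^0(G_j)^r=H^0(rG_j)\quad(r\geq1),\qquad H^0(G_b)H^0(aH)=H^0(G_b+aH).$$
We claim that $s^iH^0(G_j)\subset A_{(ia+l)d}$ for all $i\geq0$ and $0\leq j\leq b$. This holds for $(i,j)=(0,0)$. To pass from $(i,j)$ to $(i,j+1)$, take products of $q^e$ elements and apply $\psi^e$. To pass from $(i,b)$ to $(i+1,0)$, use $sH^0(G_0)\subset H^0(G_b)H^0(aH)$. This proves the claim. Any non-zero element of $y^{ld}H^0(G_0)$ now shows that $s$, and hence $g$, is almost integral.

\step3 We find $c$. Fix one choice of $V,H,d$ from Step 1, and fix $l$ as in Lemma \ref{trace} with $G=0$. Let $m\geq0$ and $g\in H^0(V_0,mL)$. By Step 2, the elements of $gH^0(lH)$ are almost integral in degree $m+ld$. We may assume that $H^0(lH)^r=H^0(rlH)$ for all $r$, so some $c'\neq0$ satisfies $c'g^rH^0(rlH)\subset A_{r(m+ld)}$ for all $r\geq1$. Taking $r=q^e$ and applying $\psi^e$ gives $gH^0(lH)\subset A_{m+ld}$. Thus any non-zero $c\in y^{ld}H^0(lH)$ satisfies $cH^0(V_0,mL)\subset A_m$ for all $m\geq0$.

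\step4 We construct $S^+$ and prove rationality. For small $\epsilon>0$ the pair $(V_0,\Delta_{V_0}+\epsilon L)$ is klt, and its log canonical divisor is $\Qq$-linearly equivalent to $\epsilon L$. Let $S^+$ be its log canonical model over $W$. The push-forward $L^+$ of $L$ is an ample $\Rr$-divisor, and $H^0(V_0,mL)=H^0(S^+,mL^+)$.

Write $L^+=\sum r_iH_i$ with $r_i>0$ and $H_i$ ample Cartier, and fix $e$. The push-forwards of the sheaves $\Oo(\lfloor q^emL^+\rfloor)$ under the $q^e$-th power Frobenius are twists of finitely many coherent sheaves by $\sum\lfloor mr_i\rfloor H_i$. So they are globally generated for $m\gg0$. Let $v$ be a prime divisor with coefficient $\lambda$ in $L^+$ and $\delta\in[0,1)$ in $\Delta_{S^+}$. The inclusion $\psi^e(cH^0(q^emL^+))\subset H^0(mL^+)$ and \eqref{dvr} give
$$\{m\lambda\}\leq\delta+(v(c)+1)/q^e\qquad(m\gg0).$$
Hence $\limsup_m\{m\lambda\}\leq\delta<1$. So $\lambda$ is rational, and $\{m\lambda\}\leq\delta$ for all $m$ by periodicity.
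\end{proof}

\subsection{The conductor of the restricted algebra}

\begin{proof}[Proof of Theorem \ref{pl}]
Let $n=\dim X$. By Lemma \ref{keel}, every $\Qq$-divisor which is numerically trivial over $Z$ is $\Qq$-linearly trivial over $Z$. So it suffices to prove that $\bigoplus_{m\geq0}f_*\Oo_X(mS)$ is finitely generated. We may assume that $B$ is a $\Qq$-divisor, that $Z$ is affine, and that $K_X+S$ is $\Qq$-linearly equivalent to a multiple of $S$.

\step1 We set up the restricted algebra. Let $B'\sim_\Qq-(K_X+S+B)$ be a multiple of the sum of many general members of a very ample linear system. On a fixed log resolution of $S^\nu$ and the different of $B$, these members have bounded multiplicities, and at most three pass through any point. So $B'$ has arbitrarily small multiplicities there, and the different of $B+B'$ on $S^\nu$ is klt.

Choose $r$ such that $r(B+B')$ is the divisor of a section $\beta$ of $-r(K_X+S)$, and such that $r(K_X+S)$ is linearly equivalent to an integral multiple of $S$. For $0\leq j<r$ choose $\theta_j\in H^0(X,-j(K_X+S))$ not vanishing along $S$. For a large power $q$ of $p$ write $q-1=ar+j$ and put $\theta=\beta^a\theta_j$. The residue of $\theta$ defines a map $\psi$ on $K=k(S)$. Its boundary on $S^\nu$ is the different of $\frac1{q-1}\dv\theta$, which is effective and klt because $q$ is large.

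Let $\pi$ be an equation of $S$ at its generic point. Put
$$\RR=\bigoplus_{m\in\Zz}H^0(X,mS)t^m,\qquad u=t/\pi,\qquad A=\RR/t\RR=\bigoplus_mA_mu^m\subset K[u^{\pm1}].$$
Then $\Spec A_0=f(S)$ and all $A_m$ are non-zero. The ring $\RR$ is the ring of functions of a $\mathbb G_m$-torsor $\mathcal G$ over the smooth locus of $Z$. It is therefore a Krull domain, and its localizations at primes of height one are local rings of divisors on $\mathcal G$.

Let $\Omega_j$ be the space of residues along $t=0$ of global sections of $\omega_{\mathcal G}(\dv t)^{j}$. A section with $j=1-p^e$ defines an operator preserving $\RR$ and $t\RR$. Hence $\psi_\vartheta(A)\subset A$ for all $\vartheta\in\Omega_{1-p^e}$. Multiplying by powers of $du/u$, we obtain from $\theta$ and $\theta_j$ non-zero elements $\theta'\in\Omega_{1-q}$ and $\theta_j'\in\Omega_{-j}$. By the choice of $r$, the bundle $\omega_{\mathcal G}(\dv t)^r$ has a nowhere vanishing section. Its residue $\gamma$ satisfies $\gamma^{\pm1}\in\Omega_{\pm r}$.

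We have $\psi_{\theta'}(gu^{qm})=\psi(g)u^m$. So Proposition \ref{fga} applies both to $(A_m)$ and to $(A_{-m})$, and gives $(S^\pm,L^\pm)$. Put $\bar A_{\pm m}=H^0(S^\pm,mL^\pm)$ for $m\geq0$. These spaces consist exactly of the almost integral elements. Hence $\bar A=\bigoplus\bar A_mu^m$ is a finitely generated normal ring, and the conductor
$$\cc=\{c\in\bar A\mid c\bar A\subset A\}$$
is non-zero. The identity $g\psi_\vartheta(c)=\psi_\vartheta(g^{p^e}c)$ shows that $\psi_\vartheta(\cc)\subset\cc$ for $\vartheta\in\Omega_{1-p^e}$. By Theorem \ref{known}(2), all sheaves $\Oo(\lfloor mL^\pm\rfloor)$ are Cohen--Macaulay. Therefore
\begin{equation}\label{cm}
\bar A[1/s]\text{ is Cohen--Macaulay for every homogeneous $s$ of non-zero degree.}
\end{equation}

\step2 We show that $\cc$ has height $\geq2$ and that $\bar A$ is klt. Let $V$ be a log resolution of $(S^\nu,\Delta_{S^\nu})$. On $V\times\mathbb P^1$ the boundary of $\theta'$ is $\Delta_V\times\mathbb P^1+V\times\{0,\infty\}$. Its only divisors of log discrepancy $\leq0$ are $V\times\{0\}$ and $V\times\{\infty\}$. These have no center on $\Spec\bar A$, because $A_{\pm1}\neq0$. So the boundary $\Delta'$ of $\theta'$ on $\Spec\bar A$ is sub-klt. Since $\psi_{\theta'}(\cc)\subset\cc$, formula \eqref{dvr} shows that $\cc$ lies in no prime $\mathfrak p\subset\bar A$ of height one.

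For such a $\mathfrak p$, choose $c\in\cc\setminus\mathfrak p$, so that $A[1/c]=\bar A[1/c]$. Let $\Oo$ be the localization of $\RR$ at the preimage of $\mathfrak p$. Then $\Oo/t\Oo=\bar A_{\mathfrak p}$ is a discrete valuation ring, so the completion $\widehat\Oo$ is regular of dimension two. Choose a normal finitely generated subring $\RR'\subset\RR$ with the same fraction field, containing $t$ and a lift of $c$, and surjecting onto $A[1/c]$ after this lift is inverted. Let $\Oo'\subset\Oo$ be the corresponding localization of $\RR'$. Its residue field has transcendence degree $n-1$, so $\dim\Oo'=2$. The map $\widehat{\Oo'}\to\widehat\Oo$ is a surjection of two-dimensional domains, hence an isomorphism. If $a/b\in\Oo$ with $a,b\in\Oo'$, then $a\in b\widehat{\Oo'}\cap\Oo'=b\Oo'$. Thus $\Oo=\Oo'$.

So $\Oo$ is regular and essentially of finite type, and its prime divisors are divisors of $\mathcal G$. By adjunction, every element of $\Omega_j$ is regular at $\mathfrak p$. Consequently $\Delta'\geq0$, and $\gamma$ generates $\omega_{\bar A}^{[r]}$. Hence $\bar A$ is klt.

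\step3 We show that $\cc$ has height $\geq3$. Choose $0\neq d\in\bar A$ with $d\,\omega_{\bar A}^{[-j]}\subset\bar A\theta_j'$ for $0\leq j<r$. Multiplying by powers of $\gamma$, we get $d\,\omega_{\bar A}^{[1-p^e]}\subset\bar A\,\Omega_{1-p^e}$ for all $e$. So every $p^{-e}$-linear map $\bar A\to\bar A$ sends $d\cc$ into $\cc$. It follows that $\cc$ lies in no prime at which $\bar A$ is strongly $F$-regular. Now apply Theorem \ref{known}(3).

\step4 We show that $Q=\bar A/A$ vanishes in large degrees. Local cohomology is computed by \v Cech complexes. We use Grothendieck's theorem that $H^2_I(R)$ is a finite module when $R$ is a normal affine domain and $I$ has height $\geq3$ \cite[VIII, 2.3]{SGA2}.

Let $I\subset\RR$ be generated by $t$ and by homogeneous lifts of finitely many generators of the $\bar A$-ideal $\cc$. Let $\mathfrak n\subset\RR$ be generated by finitely many sections of a negative multiple of $S$ which embed $X$ into a projective space over $Z$. Put $J=I+\mathfrak n$.

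If $s$ is one of these sections, then $\RR[1/s]$ is normal and finitely generated, and $I\RR[1/s]$ has height $\geq4$. By \eqref{cm} and Step 3, $H^1_I(A[1/s])=Q[1/s]$ and $H^2_I(A[1/s])=0$. So $t$ acts surjectively, with kernel $Q[1/s]$, on the finite $I$-torsion module $H^2_I(\RR[1/s])$. Thus $Q[1/s]=0$, and $Q$ is $J$-torsion. This gives $H^1_J(A)=Q$ and $H^2_J(A)=H^2_J(\bar A)$. The last module is finite over $\bar A$. By \eqref{cm}, it is killed by a power of every homogeneous element of non-zero degree. Hence it has only finitely many non-zero graded pieces.

Since $-S$ is ample, $H^0_{\mathfrak n}(\RR)=H^1_{\mathfrak n}(\RR)=0$ and $H^2_{\mathfrak n}(\RR)=\bigoplus_m H^1(X,\Oo_X(mS))$. Therefore $H^1_J(\RR)=0$, and $C=H^2_J(\RR)$ embeds in $H^2_{\mathfrak n}(\RR)$. In particular each $C_m$ is a finite $\Oo(Z)$-module. For $m\gg0$ we have exact sequences
$$0\to Q_m\to C_{m-1}\xrightarrow{\ t\ }C_m\to0.$$
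A chain of surjections of Noetherian modules stabilizes, so $Q_m=0$ for $m\gg0$.

Hence $A_{\geq0}$ is finitely generated. The ring $\RR_{\geq0}$ is generated over $\Oo(Z)$ by $t$ and by lifts of generators of $A_{\geq0}$.
\end{proof}

\section{Technical preparations}

We will prove the following statement for $d\leq3$ by induction. It is obvious for $d=0$.

\medskip
\noindent$(\mathrm T_d)$\quad\emph{In a DCC sequence of dimension $d$, all but finitely many quasi-flips are trivial.}
\medskip

In this section we fix $n\leq4$ and assume $(\mathrm T_{n-1})$. All generalized pairs in the statements have dimension $n$.

\subsection{Special termination}

\begin{lem}\label{special}
In a DCC sequence, $N_i\cap\lfloor B_i\rfloor$ and $N_i'\cap\lfloor B_{i+1}\rfloor$ are empty for $i\gg0$.
\end{lem}
\begin{proof}
A component of $\lfloor B_{i+1}\rfloor$ does not lie in $N_i'$, so it is the transform of a component of $\lfloor B_i\rfloor$. Hence we may assume that these components are the same for all $i$. Fix one of them, and let $S_i$ be its normalization on $X_i$. Adjunction gives lc generalized pairs $(S_i,B_{S_i},\Mm|_S)$. The coefficients of $B_{S_i}$ are $1$ or of the form $(m-1+\lambda)/m$, where $m$ is a positive integer and $\lambda$ is a sum of coefficients of $B_i$ and of numbers $\mu_j$. This is \cite[Lemma 3.1]{YYZ24}, whose proof takes place at points of codimension two and so applies here. Thus the coefficients lie in a DCC set.

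Restricting the divisor $F$ of the $i$-th quasi-flip shows that $S_i\bir S_{i+1}$ is a quasi-flip, whose loci are the preimages of $N_i$ and $N_i'$. These are eventually empty by $(\mathrm T_{n-1})$.
\end{proof}

\subsection{Existence of dlt and terminal models}

\begin{lem}\label{mmp}
Let $(Y,\Delta,\Mm)$ be $\Qq$-factorial dlt, and let $Y\to X$ be projective and birational, with the $\Mm_j$ nef over $X$. Suppose that $K_Y+\Delta+\Mm_Y\equiv_XF\geq0$ and $\Supp F\subset\lfloor\Delta\rfloor$. Then a $(K_Y+\Delta+\Mm_Y)$-MMP over $X$ can be run, and it ends with a $\Qq$-factorial dlt model on which $F$ is nef over $X$.
\end{lem}
\begin{proof}
Put $D=K_Y+\Delta+\Mm_Y$, and let $R$ be a $D$-negative extremal ray over $X$. Then $S\cdot R<0$ for a component $S$ of $\lfloor\Delta\rfloor$. Choose an ample $\Qq$-divisor $H$ with $(D+2H)\cdot R<0$. There is a plt pair $(Y,S+B)$ with $\lfloor B\rfloor=0$ and $K_Y+S+B\sim_{\Rr,X}D+H$. To see this, decrease the other coefficients of $\Delta$ slightly, and on a log resolution replace the sum of $\Mm$ and an ample divisor by a general member, as in \cite[Lemma 2.4]{YYZ24}.

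Every $S$-negative curve lies in $S$. So the cone theorem on $S^\nu$ gives finitely many curves $C_j$ with
$$\overline{NE}(Y/X)=\overline{NE}(Y/X)_{S\geq0}+\overline{NE}(Y/X)_{D+2H\geq0}+\sum\Rr_{\geq0}[C_j].$$
Thus $R$ is spanned by some $C_j$, and lies outside the closed cone generated by the other summands. Hence $R$ has a nef supporting $\Qq$-divisor. By Kleiman's criterion, Lemma \ref{keel} applies to a large multiple of it, and this contracts $R$. If the contraction is small, its flip exists by Theorem \ref{pl}.

Divisors trivial on $R$ descend by Lemma \ref{keel}, so the new model is $\Qq$-factorial by the usual argument \cite[3.36, 3.37]{KM98}. The step is a quasi-flip. It is thus an isomorphism at the generic point of every lc center of the new model, which is therefore dlt. Its locus on $Y$ lies in $S$, so the process stops by Lemma \ref{special}.
\end{proof}

A \emph{dlt model} is a projective crepant $\Qq$-factorial dlt model which extracts only lc places. A \emph{terminalization} is a projective crepant $\Qq$-factorial terminal model with effective boundary.

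\begin{prop}\label{models}
Let $(X,B,\Mm)$ be lc.
\begin{enumerate}
\item It has a dlt model. If it is klt, it has a terminalization.
\item Let $Y\to X$ be a dlt model and let $X\bir X'$ be a quasi-flip with loci $N,N'$. Then $X'$ has a dlt model $Y'$ such that $Y\bir Y'$ is a quasi-flip whose loci are the preimages of $N$ and $N'$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Take a log resolution $W$ to which $\Mm$ descends. Let $\Delta$ be the strict transform of $B$ plus the reduced exceptional divisor. Then $K_W+\Delta+\Mm_W\equiv_XF$, where $F=\sum a(E,X,B,\Mm)E$ is summed over the exceptional divisors. By the negativity lemma, the MMP of Lemma \ref{mmp} contracts exactly the components of $F$. Its output is a dlt model.

In the klt case, only finitely many exceptional divisors have log discrepancy $\leq1$, and we may assume that they lie on $W$ \cite[2.36]{KM98}. Give these their crepant coefficients instead of $1$, and argue in the same way.

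(2) Put $O=X\setminus N=X'\setminus N'$. Extend $Y|_O$ to a normal variety $\bar Y$, projective and birational over $X'$. Let $Y^\circ$ be as in the definition of dlt. By Hypothesis \ref{res}, there is a log resolution $W$ of $(X',B')$ to which $\Mm$ descends, which dominates $\bar Y$, and which is an isomorphism over $Y^\circ|_O$. Define $\Delta$ and $F$ for $W\to X'$ as in (1).

First run the MMP over $\bar Y$. Over $O$, the components of $F$ are exactly the exceptional divisors of $W\to\bar Y$. So over $O$ the output is small over $Y$, hence equal to $Y$ by $\Qq$-factoriality. Now $F$ is supported over $N'$. Then run the MMP over $X'$. It changes nothing over $O$, and it ends with the required $Y'$.
\end{proof}

\section{Branches of exceptional divisors}

We use the decomposition theorem \cite[6.2.5]{BBD82} in the following form. Let $T$ be regular in codimension two, let $j\colon T^\circ\to T$ be its smooth locus, and let $\pi\colon Y\to T$ be a resolution. Off a closed subset of codimension $\geq4$, the intersection complex of $T$ is a shift of $\tau_{\leq2}Rj_*\Ql$. Therefore, off this subset,
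\begin{equation}\label{dec}
\tau_{\leq2}Rj_*\Ql\ \text{ is a direct summand of }\ R\pi_*\Ql,
\end{equation}
by a map which is the identity where $\pi$ is an isomorphism.

\subsection{Points of codimension three}

\begin{lem}\label{local}
Let $\xi$ be a point of codimension three on a terminal variety $T$. Let $R$ be the strict henselization of $\Oo_{T,\xi}$, with punctured spectrum $P$. Then $\dim H^3(P)^{\Gal(k(\xi))}$ is at most the number of divisors over $T$ with center $\overline{\{\xi\}}$ and log discrepancy $2$.
\end{lem}
\begin{proof}
The scheme $P$ is regular. Let $Y\to\Spec R$ be a log resolution, defined over $\Oo_{T,\xi}$, which is an isomorphism over $P$ and whose reduced closed fiber $E$ supports an anti-ample divisor \cite{KW21}. Let $\kappa$ be the residue field of $R$. For $V$ proper over $R$, the cohomology of $V$ is that of its closed fiber. Let $\NN(V)\subset H^2(V)$ be the space of classes of degree zero on all curves in that fiber.

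\step1 We show that $\NN(Y)=0$. This can be checked after extending $k$, so in this step we assume that $k$ is uncountable. Run a $(K_Y+E)$-MMP over $R$. It contracts all of $E$, so its last model has closed fiber of dimension $\leq1$, and $\NN=0$ there. Let $g\colon V\to Z$ be a divisorial, flipping or flipped contraction of this MMP. We claim that every fiber $\Phi$ of $g$ over a closed point satisfies $H^1(\Phi)=0$ and $\NN(\Phi)=0$. The Leray spectral sequence then gives $\NN(Z)\cong\NN(V)$, and hence $\NN(Y)=0$.

If $\Phi$ is a curve, then $\NN(\Phi)=0$. Line bundles on $\Phi$ lift to the base change of $V$ to the henselization of $Z$. Since $g$ is of Fano type, the base point free theorem shows that all points of $\Pic^0(\Phi)$ are torsion. The residue field is separably closed and uncountable, so $\Pic^0(\Phi)$ is unipotent and $H^1(\Phi)=0$.

Otherwise, a positive-dimensional $\Phi$ is a contracted boundary component. As in Lemma \ref{keel}, it is universally homeomorphic to $\Phi^\nu$, which is a surface of klt del Pezzo type. Let $\Phi'\to\Phi^\nu$ be a resolution. Its fibers are trees of rational curves, so $H^i(\Phi)$ injects into $H^i(\Phi')$ for $i\leq2$. The surface $(\Phi'_{\bar\kappa})_{\rm red}$ is rational \cite[Proposition 2.26]{NT20}. Since $\Phi'$ is regular, it satisfies Poincar\'e duality, so its cohomology injects into that of a smooth rational surface. This proves the claim.

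\step2 We show that $H^2(Y)$ is spanned by classes of line bundles. Let $E^{[0]},E^{[1]},E^{[2]}$ be the disjoint unions of the components, double curves and triple points of $E$. We base change these schemes and $E$ to $\bar\kappa$, which affects neither cohomology nor $\Pic[1/p]$. Put
$$\mathcal Q=\mathbb G_{m,E^{[0]}}/\mathbb G_{m,E}=\ker(\mathbb G_{m,E^{[1]}}\to\mathbb G_{m,E^{[2]}}).$$
The obstruction to descending a line bundle from $E^{[0]}$ to $E$ lies in $H^1(E,\mathcal Q)$. The classes of degree zero on all double curves form a connected algebraic group $J$. It is an extension of $\Pic^0(E^{[1]})$ by a quotient of the group of units of $E^{[2]}$. By Kummer theory, the Tate module of $J$ tensored with $\Ql$ is $H^1(E,(\Ql)_{E^{[0]}}/(\Ql)_E)$.

By Step 1, $H^2(E)\to H^2(E^{[0]})$ is injective. So $\Pic^0(E^{[0]})\to J$ is surjective on rational Tate modules. Its cokernel is thus unipotent, hence torsion. Consequently, if a line bundle on $E^{[0]}$ has equal degrees on the two copies of each double curve, then a positive power of it is numerically equivalent to the pull-back of a line bundle on $E$.

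A further power lifts to $Y$. Indeed, a $p$-power extends to any given thickening of $E$. The obstructions beyond a large multiple of the anti-ample divisor vanish by Serre vanishing. Grothendieck's existence theorem and Artin approximation then give a line bundle on $Y$.

Now let $\beta\in H^2(Y)$. On each component of $E$, the degrees of $\beta$ on curves are those of a $\Ql$-combination of line bundles. These combinations have matching degrees on the double curves, which is a linear condition defined over $\Qq$. So some element of $\Pic(Y)\otimes\Ql$ has the same degrees as $\beta$. Its class is $\beta$ by Step 1.

\step3 We conclude. By \eqref{dec}, $H^2(Y)\to H^2(P)$ is surjective, so $H^2(P)$ is spanned by divisor classes. The Galois group therefore acts on it through a finite quotient. By averaging, the invariants are spanned by $\Cl(R^h)$, where $R^h$ is the henselization of $\Oo_{T,\xi}$. By Verdier duality, $H^3(P)$ is dual to $H^2(P)$. Hence
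$$\dim H^3(P)^{\Gal(k(\xi))}\leq\operatorname{rank}\Cl(R^h).$$
Let $V\to\Spec R^h$ be a small $\Qq$-factorialization, with $s$ exceptional curves. By the base point free theorem, a divisor of degree zero on all of them is torsion in $\Cl(R^h)$. So the rank is at most $s$. Since $V$ is terminal, it is regular at the generic points of these curves. Blowing them up gives $s$ distinct divisors of log discrepancy $2$ over the closed point. Henselization changes neither the set of divisors over the closed point nor their log discrepancies.
\end{proof}

\subsection{The branch inequality}

\begin{proof}[Proof of Theorem \ref{branch}]
\leavevmode
\step1 We reduce to a vanishing of residues. Let $C$ be the singular locus of $D$, and let $\widetilde C$ be its preimage in $D^\nu$. Consider
$$\res\colon H^{\BM}_{2n-3}(D)\to H^{\BM}_{2n-3}(D^\nu\setminus\widetilde C)\to H^{\BM}_{2n-4}(\widetilde C).$$
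By the localization sequences, its image is the kernel of
$$H^{\BM}_{2n-4}(\widetilde C)\to H^{\BM}_{2n-4}(C)\oplus H^{\BM}_{2n-4}(D^\nu).$$
So $\res$ has rank at least $\sum(r(\eta)-1)-\rho(D^\nu)$.

Since $T$ is regular in codimension two, $H^{\BM}_{2n-3}(D)=H^3_D(T,Rj_*\Ql)$. A class $\alpha$ in this space determines a section of $R^3j_*\Ql$ supported on $D\setminus T^\circ$. By Lemma \ref{local}, the vanishing of this section at all points of codimension three imposes at most $\sigma$ linear conditions. It remains to show that $\res\alpha=0$ when these conditions hold. This is local on $X$, so we assume that $X$ is affine.

\step2 We lift $\alpha$ to a resolution. Choose an effective anti-ample divisor on $T$ containing $D$, and a log resolution $\pi\colon Y\to T$ of it. As $T$ is $\Qq$-factorial, there is an anti-ample divisor $G=\sum h_iE_i$ on $Y$, with all $h_i>0$, whose support is snc and contains $\pi^{-1}(D)$. We let $Z$ range over the components of the intersections $E_i\cap E_j$.

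If $n=3$, let $\Pi=\emptyset$. If $n=4$, let $\Pi\subset T$ be a finite set off which \eqref{dec} holds and the above section vanishes, and which contains every $\pi(Z)$ that is a point. Put $Y'=Y\setminus\pi^{-1}(\Pi)$. Off $\Pi$, the class $\alpha$ lifts to $H^3_D(\tau_{\leq2}Rj_*\Ql)$. By \eqref{dec}, we obtain a class in $H^{\BM}_{2n-3}(\pi^{-1}(D)\cap Y')$ which agrees with $\alpha$ on a dense open subset of $D$.

Let $c_{i,Z}$ be the residue of this class on $E_i$ along $Z\subset E_i\cap E_j$. We put $c_{i,Z}=0$ unless $Z$ meets $Y'$ and $E_i,E_j\subset\pi^{-1}(D)$. As in Step 1:
\begin{enumerate}
\item[(a)] $c_{i,Z}=-c_{j,Z}$ for $Z\subset E_i\cap E_j$;
\item[(b)] the divisor $c_i=\sum_Zc_{i,Z}Z$ on $E_i$ has degree zero on every proper curve in $E_i\cap Y'$.
\end{enumerate}
It suffices to prove that such a system of numbers is zero. The conditions are linear over $\Qq$, so we may assume that the $c_{i,Z}$ are real. Suppose that they are not all zero. Let $d$ be the largest dimension of $f\pi(Z)$ among those $Z$ with $c_{i,Z}\neq0$.

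\step3 We exclude $d=n-2$. Localize $X$ at the generic point of such an $f\pi(Z)$. We get a resolution of a rational surface singularity, whose dual graph is a tree. The $Z$ with non-zero coefficient give a non-empty set of edges. By (b), no vertex lies on exactly one of these edges. This is impossible in a tree.

\step4 We exclude $d\leq n-3$. Let $L=Y$ if $n=3$. If $n=4$, let $L$ be the pull-back of a general hyperplane section of $X$ when $d=1$, and of $T$ when $d=0$. For each $Z$ with non-zero coefficient, $\gamma_Z=Z\cdot L$ is an effective proper $1$-cycle in $Y'$. At least one of these cycles is non-zero. By (b),
$$0=\sum_i\frac1{h_i}\sum_{Z\subset E_i}c_{i,Z}\,(c_i\cdot\gamma_Z)_{E_i}.$$
Let $Q$ range over the components of the triple intersections $E_i\cap E_j\cap E_l$ which lie in some $Z$ with non-zero coefficient, and put $t_Q=\deg(Q\cdot L)\geq0$. For $Z\subset E_i\cap E_j$ we have $(Z\cdot\gamma_Z)_{E_i}=E_j\cdot\gamma_Z$ and
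$$(h_iE_i+h_jE_j)\cdot\gamma_Z=G\cdot\gamma_Z-\sum_{Q\subset Z}h_lt_Q.$$
Write $c_{ij},c_{jl},c_{li}$ for the coefficients, on $E_i,E_j,E_l$ respectively, of the three double loci through $Q$. Expanding the sum and using (a), we obtain
$$0=\sum_Z\frac{c_{i,Z}^2}{h_ih_j}\,G\cdot\gamma_Z-\sum_Q\frac{t_Q}{h_ih_jh_l}\,(h_lc_{ij}+h_ic_{jl}+h_jc_{li})^2.$$
The right-hand side is negative because $-G$ is ample. This contradiction finishes the proof.
\end{proof}

\section{Termination of flips in the klt case}\label{kltsec}

We recall a standard computation \cite[Section 1]{AHK07}. Let $V$ be smooth, and let $\Delta=\sum b_SS$ have smooth support and coefficients in $(0,1)$. An exceptional divisor of log discrepancy $<2$ has center of codimension two, contained in some $S$. It is an \emph{echo} of $S$: it arises by blowing up the generic point of this center, and then repeatedly the point above it on the strict transform of $S$. The $m$-th echo has log discrepancy $1+m(1-b_S)$.

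\begin{prop}\label{klt}
Let $n\leq4$ and assume $(\mathrm T_{n-1})$. In a DCC sequence of klt generalized pairs of dimension $n$, the locus $N_i$ has codimension $\geq2$ and $N_i'$ has codimension $\geq3$ for $i\gg0$.
\end{prop}
\begin{proof}
Write $a_i(E)=a(E,X_i,B_i,\Mm)$. We freely discard initial terms of the sequence.

\step1 We deal with divisors. A prime divisor $E\subset N_i'$ satisfies $a_i(E)<a_{i+1}(E)\leq1$. So it belongs to the finite set $\{E\mid a_1(E)<1\}$, and its coefficient in $B_{i+1}$ is smaller than in every earlier boundary. By the DCC, this happens finitely often. After that no divisor is extracted, and by Lemma \ref{rho} only finitely many are contracted. So we may assume that $N_i$ and $N_i'$ have codimension $\geq2$, and that $B_{i+1}$ is the strict transform of $B_i$. If $n\leq2$, we are done by Lemma \ref{qflip}(2). Let $n\geq3$.

The finite set $\mathcal E$ of exceptional divisors with $a_i\leq1$ can only shrink, so we may assume that it is constant. Fix $\epsilon>0$ with $a_1\geq\epsilon$ on $\mathcal E$. Let $\Lambda\ni0$ be the additive monoid generated by the coefficients of $B_1$ and the $\mu_j$. Its bounded subsets are finite.

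\step2 Let $\eta$ be the generic point of a component of $N_i'$ of codimension two. We show that if $i\gg0$, there is an exceptional divisor $E\notin\mathcal E$ with
\begin{equation}\label{jump}
a_i(E)<a_{i+1}(E)=2-\lambda,\qquad\lambda\in\Lambda.
\end{equation}
If $X_{i+1}$ is regular at $\eta$, then the blow-up of $\eta$ satisfies \eqref{jump}, although it may lie in $\mathcal E$.

Otherwise let $E_1,\dots,E_s$ be the exceptional curves of the minimal resolution $V$ at $\eta$. Put $d_j=\dim_{k(\eta)}H^0(\Oo_{E_j})$ and $m_{jl}=-E_l\cdot E_j/d_j\in\Zz$. Let $\widetilde B$ be the strict transform of $B_{i+1}$. Then
$$\sum_lm_{jl}\big(1-a_{i+1}(E_l)\big)=y_j:=(K_V+\widetilde B+\Mm_V)\cdot E_j/d_j\in\Zz_{\geq0}+\Lambda.$$
By the negativity lemma all $E_j$ lie in $\mathcal E$, so $s$ is bounded. Adjunction gives $m_{jj}-2\leq y_j\leq m_{jj}(1-\epsilon)$, so $m_{jj}\leq2/\epsilon$. Negative definiteness then bounds the other entries. There are thus finitely many possible non-degenerate systems, and $a_{i+1}(E_1)$ lies in a fixed finite set.

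A member of $\mathcal E$ can have its log discrepancy increase to a value in a fixed finite set only finitely often. This proves the assertion.

\step3 We choose weights. Fix an integer $e>0$ such that $\lambda\mapsto\lfloor e\lambda\rfloor$ is strictly increasing on $\Lambda\cap[0,1]$. For $0<x\leq1$ put
$$x^-=\max\{\lambda\in\Lambda\mid\lambda<x\},\qquad w(x)=1+\lfloor ex^-\rfloor,$$
and put $w(x)=0$ for $x\leq0$. Then $w$ is non-decreasing, and $w(\lambda)\leq\lfloor e\lambda\rfloor$ for $\lambda\in\Lambda\cap[0,1]$. It has two further properties.
\begin{enumerate}
\item[(i)] If $\lambda\in\Lambda$ and $\lambda<x\leq1$, then $w(x)>w(\lambda)$.
\item[(ii)] If $x_1,\dots,x_s>0$ have sum $\leq1$ and at most $r$ of them lie outside $\Lambda$, then $w(\sum x_j)\geq\sum w(x_j)-\max\{r-1,0\}$.
\end{enumerate}
The first is clear. For the second, we may assume that $1\leq r\leq s$ and that $x_j\in\Lambda$ for $j>r$. Then $(\sum x_j)^-\geq\sum_{j\leq r}x_j^-+\sum_{j>r}x_j$, and the round-down is superadditive.

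\step4 We define the difficulty. By Proposition \ref{models}, $X_i$ has a terminalization $(T_i,\sum b_{S,i}S,\Mm)$. It extracts exactly $\mathcal E$, so the $T_i$ are isomorphic in codimension one. The coefficients $b_{S,i}$ do not increase with $i$. We may therefore assume that the set of components $S$ is constant, and that so is each term of the finite sums
$$\bar w(S)=\sum_{m\geq1}w\big(1-m(1-b_{S,i})\big)\geq1.$$
For $E$ exceptional over $T_i$, put $w_i(E)=w(2-a_i(E))$. Let $S_i^\nu$ be the normalization of $S$ on $T_i$.

Call an open set $O\subset T_i$ \emph{good} if its complement has codimension $\geq2$, both $O$ and the support of the boundary on $O$ are smooth, and $\Mm$ descends over $O$. Let $n_{S,i}$ be the number of prime divisors of $S_i^\nu$ lying over $T_i\setminus O$. Define
$$\delta_i=\sum_{\operatorname{center}(E)\subset T_i\setminus O}w_i(E)+\sum_S\bar w(S)\big(\rho(S_i^\nu)-n_{S,i}\big).$$
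To see that the first sum is finite, take a log resolution to which $\Mm$ descends and on which the $S$ are disjoint. Its exceptional divisors have negative crepant coefficients. So a divisor with $a_i<2$ either lies on this resolution, or is one of finitely many echoes over a prime divisor of some $S$. Only finitely many of these prime divisors lie over $T_i\setminus O$.

The integer $\delta_i$ does not depend on $O$. Indeed, removing from $O$ a prime divisor of $S$ adds $\bar w(S)$ to the first sum and subtracts it from the second.

\step5 We show that $\delta_i$ does not increase. Choose a common good open set $O$ of $T_i$ and $T_{i+1}$. By Lemma \ref{rho}, $\rho(S_i^\nu)-n_{S,i}=\rho(S_{i+1}^\nu)-n_{S,i+1}$. If the center of $E$ meets $O$, then $w_i(E)=w_{i+1}(E)$ by the description of the echoes. Hence
$$\delta_i-\delta_{i+1}=\sum_E\big(w_i(E)-w_{i+1}(E)\big),$$
and all terms are non-negative. By \eqref{jump} and (i), we have $\delta_i>\delta_{i+1}$ whenever $N_i'$ has a component of codimension two.

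\step6 We show that $\delta_i\geq0$, which completes the proof. Let $\eta\in T_i\setminus O$ have codimension two, and let $r_S(\eta)$ be the number of points of $S_i^\nu$ over it. Then $n_{S,i}=\sum_\eta r_S(\eta)$. Let $D$ be the sum of those $S$ which are exceptional over $X_i$, and put $r(\eta)=\sum_{S\subset D}r_S(\eta)$. The other components have coefficients in $\Lambda$.

As $T_i$ is terminal, it is regular at $\eta$. The blow-up $E_1$ of $\eta$ satisfies
$$1>2-a_i(E_1)\geq\sum b_{S,i}\operatorname{mult}_\eta S\geq\sum b_{S,i}r_S(\eta).$$
By (ii), $w_i(E_1)\geq\sum r_S(\eta)w(b_{S,i})-\max\{r(\eta)-1,0\}$. The terms of $\bar w(S)$ with $m\geq2$ vanish unless $b_{S,i}>\frac12$. At most one such $S$ passes through $\eta$, and it is regular there. Its $m$-th echo has weight at least $w(1-m(1-b_{S,i}))$. Therefore
$$\sum_{\operatorname{center}(E)=\overline{\{\eta\}}}w_i(E)-\sum_S\bar w(S)r_S(\eta)\geq-\max\{r(\eta)-1,0\}.$$

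At points of codimension two, $X_i$ is numerically klt and hence has rational singularities \cite[Section 2.2]{Kol13}. So Theorem \ref{branch} applies to $T_i\to X_i$ and $D$. The components of $D$ are $\Qq$-Cartier and have positive coefficients. Hence each of the $\sigma$ divisors counted in that theorem has $a_i<2$, and so has weight at least $1$. We conclude that
$$\delta_i\geq\sigma+\rho(D^\nu)-\sum_{\eta\in D}(r(\eta)-1)\geq0.\qedhere$$
\end{proof}

\section{Termination of lc flips}

\begin{thm}\label{lc}
In a DCC sequence of dimension $n\leq4$, the locus $N_i$ has codimension $\geq2$ and $N_i'$ has codimension $\geq3$ for $i\gg0$. In particular, $(\mathrm T_n)$ holds for $n\leq3$.
\end{thm}
\begin{proof}
The second assertion follows from the first by Lemma \ref{qflip}(2). By induction we may therefore assume $(\mathrm T_{n-1})$. By Proposition \ref{models}, the sequence lifts to a DCC sequence of dlt models $(Y_i,B_{Y_i},\Mm)$, whose loci are the preimages of $N_i$ and $N_i'$. The non-klt locus of $(X_i,B_i,\Mm)$ is the image of $\lfloor B_{Y_i}\rfloor$. By Lemma \ref{special}, $N_i$ and $N_i'$ avoid the non-klt loci for $i\gg0$. Removing these loci leaves a DCC sequence of klt generalized pairs with the same $N_i$ and $N_i'$. Now apply Proposition \ref{klt}.
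\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X_i\to Z_i\leftarrow X_{i+1}$ is an infinite sequence of flips. By Lemma \ref{qflip} and Theorem \ref{lc}, we have $\dim X=4$, and we may assume that $\dim N_i=2$ and $\dim N_i'=1$ for all $i$. The common image of these loci in $Z_i$ is then finite.

We finish as in \cite[5-1-15]{KMM87}. For a variety $V$, let $h(V)$ be the dimension of the subspace of $H^4(V)^*$ spanned by the classes of proper surfaces. Every proper surface in $Z_i$ is the image of one in $X_i$. A surface in $N_i$ is proper and maps to a point, and its class is non-zero on the square of an ample class. So $h(Z_i)<h(X_i)$.

The higher direct images of $\Ql$ under $X_{i+1}\to Z_i$ have finite support and vanish in degrees $>2$. So $H^4(Z_i)\to H^4(X_{i+1})$ is surjective, and $h(X_{i+1})\leq h(Z_i)$. Thus $h(X_i)$ is an infinite strictly decreasing sequence of non-negative integers, which is impossible.
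\end{proof}

\end{document}
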